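# Degree-Bounded Group Steiner Trees and Telephone Multicast via Low-Degree Hierarchies

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of finding a cheap tree in an undirected $n$-vertex graph that touches each of $q$ given groups of vertices and respects a degree bound at every vertex. Hajiaghayi asked whether the cost and the degrees can both be approximated within polylogarithmic factors in polynomial time.

This was known for trees and bounded-treewidth graphs [KN22, GKL+22, DKL24], and for general graphs only in quasi-polynomial time [GKL+22]. We prove the following.

- **Degree-Bounded Group Steiner Trees.** On every undirected graph, a randomized polynomial-time algorithm loses $O(\log^6 n\log 2q)$ in cost and $O(\log^3 n\log nq)$ in degree. It can simultaneously respect a bound on the radius up to a factor $O(\log^4 n)$.
- **Telephone $k$-Multicast.** We give an $O(\log^7 n)$-approximation for the time needed to inform any $k$ out of $t$ terminals in an undirected graph. The ratio of Hathcock, Kortsarz, and Ravi [HKR24] is $\tilde O(t^{1/3})$.
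- **Multicommodity Multicast.** We give an $O(\log^{10} n)$-approximation for the time needed to serve $q$ sender–receiver pairs. The ratio of Nikzad and Ravi [NR14] is $2^{O(\sqrt{\log q}\log\log q)}$.

All three results come from a length-constrained counterpart of the hierarchy that Long, Pettie, and Saranurak [LPS25] built for connectivity labels under vertex faults.

## 1 Introduction

A *group Steiner tree* is a tree that contains at least one vertex from each of the given sets $S_1,\dots,S_q\subseteq V$. Garg, Konjevod, and Ravi [GKR00] showed how to approximate the cheapest one when the input is a tree. Together with probabilistic tree embeddings [Bar96, FRT04], this gives ratio $O(\log^2 n\log q)$ on all graphs. Ratio $\log^{2-\epsilon}n$ is impossible unless NP has quasi-polynomial Las Vegas algorithms [HK03].

Degree bounds are well understood when the vertices to be connected are fixed in advance. Fürer and Raghavachari [FR94] find a Steiner tree whose maximum degree is within one of the optimum. Singh and Lau [SL15] find a spanning tree of at most the optimal cost that exceeds each degree bound by at most one.

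**Group Steiner Trees under Degree Bounds.** The two theories are hard to combine, because tree embeddings do not preserve degrees. Some loss in degree is unavoidable, since on a star the degree of the center encodes Set Cover. At the 2016 Flexible Network Design workshop, Hajiaghayi asked for a polynomial-time algorithm with polylogarithmic losses (see [KN22, GKL+22]).

Kortsarz and Nutov [KN22] and Guo et al. [GKL+22] gave such algorithms when the input is a tree. Kortsarz and Nutov also handled bounded treewidth without costs, and Dinitz, Kortsarz, and Li [DKL24] handled bounded treewidth with costs. For general graphs, the algorithm of [GKL+22] takes quasi-polynomial time. We know of no earlier polynomial-time polylogarithmic approximation for general graphs, even without costs.

**Telephone Multicast.** In the *telephone model*, each round consists of a matching of edges, and matched vertices pass on all the messages they know. Ravi [Rav94] related fast schedules to subgraphs of small degree and small diameter. Sending one message to all of a set of terminals can be approximated within a sublogarithmic factor [EK06].

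Two generalizations have remained much harder. In *$k$-multicast* it suffices to inform any $k$ of the $t$ terminals [HKR24]. In *multicommodity multicast* there are $q$ pairs $(s_i,t_i)$, and $t_i$ must learn the message of $s_i$ [NR14]. For the latter, a polylogarithmic ratio was known on planar graphs [IRRS18]. See Table 1.

| Reference | Guarantee | Graphs | Time |
|---|---|---|---|
| **Degree-bounded group Steiner tree** | (cost, degree) | | |
| [GKL+22] | $O(\log n\log q),\ O(\log n)$ | trees | polynomial |
| [KN22] | no costs, $O(\log^3 n)$ | bounded treewidth | polynomial |
| [DKL24] | polylog, polylog | bounded treewidth | polynomial |
| [GKL+22] | $O(\log n\log q),\ O(\log^2 n)$ | all | quasi-polynomial |
| **new** | $O(\log^6 n\log 2q),\ O(\log^3 n\log nq)$ | all | polynomial |
| **Telephone $k$-multicast** | | | |
| [HKR24] | $\tilde O(t^{1/3})$ | all | polynomial |
| **new** | $O(\log^7 n)$ | all | polynomial |
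| **Multicommodity multicast** | | | |
| [NR14] | $2^{O(\sqrt{\log q}\log\log q)}$ | all | polynomial |
| [IRRS18] | polylog | planar | polynomial |
| **new** | $O(\log^{10} n)$ | all | polynomial |

*Table 1: The best earlier bounds that we know of, for undirected graphs. The new algorithms are randomized. The new multicast ratios depend on $n$, so the earlier ones can be smaller when $t$ or $q$ is very small.*

**Our Results.** We give randomized polynomial-time algorithms with the following guarantees.

1. A polylogarithmic approximation of the cost, degrees, and radius of a group Steiner tree, all at once (Theorem 2.1). This answers Hajiaghayi's question.
2. The same for trees that must contain $k$ terminals, and hence a polylogarithmic approximation for $k$-multicast (Theorem 3.1).
3. A polylogarithmic approximation for multicommodity multicast (Theorem 4.1).

We have not optimized the exponents.

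**Related Work: Expander Hierarchies.** Long, Pettie, and Saranurak [LPS25] divide the vertices of any graph into $O(\log n)$ levels. After the levels above $i$ are deleted, the level-$i$ vertices of each component form a vertex-expanding set, and so have a low-degree Steiner tree. This strengthens the low-degree hierarchy of Duan and Pettie [DP20].

Length-constrained expanders were introduced by Haeupler, Räcke, and Ghaffari [HRG22] and extended to vertex capacities in [HLSW25]. Fault-tolerant labels for approximate distances appear in [HLRS26, Lon26]. Without degree bounds, hop-constrained group Steiner trees were approximated in [HHZ21].

**Our Techniques.** We use the idea of [LPS25] to replace tree embeddings. Any connected subgraph, however large, meets one of a few low-degree structures that can be named from any one of its vertices. An approximation algorithm can buy such a structure in place of an unknown part of the optimal tree. Separators play a similar role in [KN22, IRRS18], but only in restricted graph classes.

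Because edges have costs, these structures must also be short, so we rebuild the hierarchy with lengths. The construction combines three classical ingredients: the greedy spanner [ADD+93], exponential congestion weights [AAF+97], and ball carving with random radii [Bar96]. Girth arguments have been used for length-constrained expanders before [HHT23].

We then unfold the hierarchies into one tree of polynomial size. This uses height $O(\log n/\log\log n)$, a device familiar from [CEK06]. The rounding on that tree follows [GKR00], and its degree analysis follows [GKL+22].

Throughout, logarithms are binary, $n\ge 4$, and running times are in expectation.

## 2 Degree-Bounded Group Steiner Trees

An instance consists of:

- an undirected graph $G=(V,E)$ with nonnegative edge costs $c$ and nonnegative edge lengths $d$;
- integer degree bounds $b(v)\ge1$;
- a root $r$ and groups $S_1,\dots,S_q$;
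- budgets $W\ge0$ and $D\in[0,\infty]$.

A tree is *valid* if it contains $r$ and meets every group. Its *radius* is the largest $d$-length of a path in the tree that starts at $r$. A valid tree is *feasible* if its cost is at most $W$, its radius is at most $D$, and every vertex $v$ has degree at most $b(v)$. This section proves our main theorem.

**Theorem 2.1.** *There is a randomized polynomial-time algorithm that, given an instance with a feasible tree, returns with high probability a valid tree $T$ such that*
$$c(T)\le O(\log^6 n\log 2q)\,W,\qquad \deg_T(v)\le O(\log^3 n\log nq)\,b(v)\quad\text{for all }v,$$
*and the radius of $T$ is $O(\log^4 n)\,D$.*

To approximate the minimum cost, set $D=\infty$ and try $W=0$ and all powers of two in the range of possible costs. If no root is given, try every vertex.

### 2.1 Overview and Challenges

**The First Challenge.** Split an optimal tree recursively into connected pieces, and choose one vertex in each piece. Joining the vertex of every piece to the vertex of its parent piece gives a near-optimal solution. One can search for this solution by rounding a linear program over all sequences of chosen vertices. There are $n$ choices at each level of the recursion, however, so the program has quasi-polynomial size.

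The hierarchy of [LPS25] reduces the number of choices. Let $P$ be a connected subgraph, and let $i$ be the highest level that it meets. Then $P$ lies in one component of the levels up to $i$, and it meets the *core* of that component, namely its level-$i$ vertices. Each vertex lies in only $O(\log n)$ such components. Moreover, the cores can all be connected internally by a subgraph of polylogarithmic degree. So we can represent $P$ by a core rather than by a vertex.

**The Second Challenge.** The tree that spans a core may be far more expensive than $P$. We therefore need a hierarchy for each distance scale, in which the cores have small diameter. Section 2.2 constructs it directly. It keeps the consequence of expansion that we need, low-degree connectivity, and does not use the theorems of [LPS25] as black boxes.

### 2.2 First Tool: Length-Constrained Hierarchies

Fix nonnegative edge lengths $\ell$. The diameter of a subgraph is always measured inside that subgraph.

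**Definition 2.2 (Hubs).** A *hub* is a pair $(C,K)$ with $\emptyset\ne K\subseteq C\subseteq V$. We call $C$ its *cluster* and $K$ its *core*. The hub *catches* a subgraph $P$ if $V(P)\subseteq C$ and $V(P)\cap K\neq\emptyset$.

**Theorem 2.3.** *There are $\lambda=O(\log^2 n)$ and $\alpha=O(\log^3 n)$ for which the following holds. Given $G$ and $\ell$, a randomized polynomial-time algorithm computes a family of hubs and a subgraph $H$, the* backbone, *such that:*

1. *Every vertex lies in at most $\lambda$ clusters.*
2. *$H$ has maximum degree $O(\log^3 n)$, and any two vertices of one core are at $\ell$-distance at most $\alpha$ in $H$.*
3. *Every fixed connected subgraph of $\ell$-diameter at most $1$ is caught by some hub, with probability at least $1-n^{-10}$.*

Given vertex weights $x\ge0$, define the *weight* of a path $Q$ to be $\ell(Q)+x(V(Q))$. We view $x$ as a fractional vertex cut. The first lemma finds a small cut such that the terminals it fails to separate can be joined with low degree.

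**Lemma 2.4 (Cut or Route).** *Let $U\subseteq V$ be nonempty and let $\rho\geq1$ be an integer. In time polynomial in the input size and $\rho$, one can compute weights $x\ge 0$ with $x(V)=|U|/\rho$ and a subgraph $H$ of maximum degree $O(\rho+\log n)$ with the following property. Any two vertices of $U$ that are joined in $G$ by a path of weight at most $1$ are at $\ell$-distance at most $2\lceil\log n\rceil$ in $H$.*

*Proof.* Put $k=|U|$ and $\tau=\lceil\log n\rceil$. We maintain $H$ and an auxiliary graph $A$ on $U$, both initially without edges. Let $\mathrm{load}(v)$ be the number of paths added to $H$ so far that contain $v$. At all times, set
$$\Phi=\sum_{v\in V}2^{\mathrm{load}(v)},\qquad x(v)=\frac k\rho\cdot\frac{2^{\mathrm{load}(v)}}{\Phi}.$$

Suppose that some $u,u'\in U$ are more than $2\tau$ hops apart in $A$ but are joined in $G$ by a path $Q$ of weight at most $1$. Then add the edge $uu'$ to $A$ and the path $Q$ to $H$. Repeat until no such pair exists.

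The girth of $A$ always exceeds $2\tau$. By the Moore bound, $A$ has at most $k^{1+1/\tau}+k\le3k$ edges, so there are at most $3k$ steps. A step increases $\Phi$ by
$$\sum_{v\in Q}2^{\mathrm{load}(v)}=x(V(Q))\cdot\frac{\rho\Phi}{k}\le\frac{\rho}{k}\,\Phi.$$
Hence $\Phi\le ne^{3\rho}$ throughout, and every load is at most $\log n+5\rho$. The degree of a vertex in $H$ is at most twice its load.

Return the final $x$ and $H$. Two vertices of $U$ joined by a path of weight at most $1$ are within $2\tau$ hops in $A$. Each edge of $A$ corresponds to a path in $H$ of $\ell$-length at most $1$, which gives the distance bound. ∎

The second lemma rounds the fractional cut. Let $\eta=2\ln(4n)$.

**Lemma 2.5 (Carving).** *Given $\ell$ and $x$, a randomized polynomial-time algorithm partitions $V$ into a set $B$ and a family of clusters such that:*

1. *Each cluster $C$ has a center that reaches every vertex of $C$ by a path in $G[C]$ of weight at most $1/2$.*
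2. *$|B|\le4\eta\,x(V)$.*
3. *Let $P$ be a fixed connected subgraph of $\ell$-diameter at most $\delta$. The probability that $P$ avoids $B$ and yet lies in no single cluster is at most $2\eta\delta$.*

*Proof.* While vertices remain, pick one of them, $z$. For each remaining $v$, let $w^+(v)$ be the least weight of a $z$–$v$ path in the remaining graph, and let $w^-(v)=w^+(v)-x(v)$. Draw $R$ from the exponential distribution of rate $\eta$. Make $\{v:w^+(v)\le R\}$ a cluster, if it is nonempty, and add $\{v:w^-(v)\le R<w^+(v)\}$ to $B$. Remove both sets. Since $w^-(z)=0$, there are at most $n$ steps.

A vertex $v$ is removed in the first step with $R\ge w^-(v)$. By memorylessness, it then enters $B$ with probability at most $\eta x(v)$. Thus $\mathbb E|B|\le\eta\,x(V)$.

Now consider a step at whose start $P$ is intact. Let $p$ minimize $w^-$ on $P$, and let $p'$ maximize $w^+$ on $P$. Fix a path $p=v_0,\dots,v_m=p'$ in $P$ of $\ell$-length at most $\delta$. The step removes a vertex of $P$ exactly when $R\ge w^-(p)$. Condition on this event, under which $R$ has density at most $\eta$.

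If $R\ge w^+(p')$, then $P$ lies in the new cluster. Otherwise, let $i$ be the least index with $R<w^+(v_i)$. Either $v_i$ enters $B$, or $i\ge1$ and
$$w^+(v_{i-1})\le R<w^-(v_i)\le w^+(v_{i-1})+\ell(v_{i-1}v_i).$$
The second alternative confines $R$ to a set of measure at most $\delta$. Exactly one step is the first to remove a vertex of $P$, so the event in item 3 has probability at most $\eta\delta$.

Some radius exceeds $1/2$ with probability at most $ne^{-\eta/2}=1/4$. Item 2 fails with probability at most $1/4$, by Markov's inequality. We restart the whole process until neither happens. This at most doubles the probability in item 3. Item 1 holds because a least-weight path from $z$ to a vertex of its cluster stays inside that cluster. ∎

*Proof of Theorem 2.3.* Put $h=\lfloor\log n\rfloor+1$, $\rho=\lceil8\eta\rceil$, and $\ell'=\ell/(4\eta h)$. Start with $U_0=V$. For $i=0,1,\dots$, as long as $U_i\neq\emptyset$, do the following in the whole graph $G$ with lengths $\ell'$.

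- Apply Lemma 2.4 to $U_i$, obtaining $x_i$ and $H_i$.
- Apply Lemma 2.5 to $x_i$, and let $U_{i+1}$ be the resulting set $B$.
- For each resulting cluster $C$ that meets $U_i$, create the hub $(C,\,C\cap U_i)$.

We have $|U_{i+1}|\le4\eta|U_i|/\rho\le|U_i|/2$, so there are at most $h$ levels. Every vertex lies in at most one cluster per level, and $\bigcup_iH_i$ has maximum degree $O(\log^2n)$.

Two vertices of a level-$i$ core are joined through the center of their cluster, and hence by a path of weight at most $1$. Their $\ell$-distance in $H_i$ is therefore at most $\alpha:=8\eta h\lceil\log n\rceil$.

Let $P$ be connected with $\ell$-diameter at most $1$. At each level, the event in Lemma 2.5(3) has probability at most $1/(2h)$. With probability at least $1/2$ it occurs at no level. In that case, take the largest $i$ such that $P$ meets $U_i$. Since $P$ avoids $U_{i+1}$, it lies in one level-$i$ cluster, and the hub of that cluster catches it.

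Finally, build $\lceil10\log n\rceil$ such hierarchies independently. Output all of their hubs, and let $H$ be the union of all their subgraphs $H_i$. ∎

### 2.3 Second Tool: Rounding on Shallow Trees

Let $\mathcal T$ be a rooted tree whose nodes have levels in $\{0,\dots,J\}$. The root has level $J$, and each other node $a$ is one level below its parent $p(a)$. Write $\mathcal T_a$ for the subtree rooted at $a$.

Suppose that $y_{\rm root}=1$ and $0\le y_a\le y_{p(a)}$ for all other $a$. A *trial* selects the root, and then selects each child $a$ of a selected node independently with probability $y_a/y_{p(a)}$. So $a$ is selected with probability $y_a$. The two parts of the next lemma are versions of the arguments in [GKR00] and [GKL+22], respectively.

**Lemma 2.6.**

1. *Let $z\ge0$ be weights on the level-$0$ nodes, of total $1$, with $z(\mathcal T_a)\le y_a$ for all $a$. A trial selects a node of positive weight with probability at least $1/(J+1)$.*
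2. *Suppose that each selected node $a$ independently draws a value $X_a\in[0,1]$ of mean $\mu_a$, and that $\sum_{a'\in\mathcal T_a}y_{a'}\mu_{a'}\le y_a$ for all $a$. Let $Z$ be the sum of all values drawn in $N$ independent trials. Then $\Pr[Z>2N+4(J+1)s]\le e^{-s}$ for all $s>0$.*

*Proof.* Discard the nodes with $y_a=0$.

(1) Let $Y$ be the sum of $z_u/y_u$ over the selected level-$0$ nodes $u$, so that $\mathbb EY=1$. Two nodes $u,u'$ with lowest common ancestor $a$ are both selected with probability $y_uy_{u'}/y_a$. Hence
$$\mathbb EY^2\le\sum_uz_u\sum_{a:\,u\in\mathcal T_a}\frac{z(\mathcal T_a)}{y_a}\le J+1.$$
By Cauchy–Schwarz, $\Pr[Y>0]\ge1/(J+1)$.

(2) Let $Z_a$ be the sum drawn in $\mathcal T_a$ in one trial, conditioned on $a$ being selected. By hypothesis, $m_a:=\mathbb EZ_a\le1$. Put $\theta=1/(4(J+1))$ and $\gamma_j=1+4\theta(j+1)\le2$. We show by induction on the level $j$ of $a$ that
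$$\mathbb Ee^{\theta Z_a}\le e^{\gamma_j\theta m_a}.$$

We use the inequality $e^\xi-1\le\xi(1+\xi)$ for $\xi\in[0,1]$. The draw at $a$ contributes a factor of at most $e^{(1+\theta)\theta\mu_a}\le e^{\gamma_j\theta\mu_a}$. A child $a'$, selected with probability $\pi=y_{a'}/y_a$, contributes an independent factor of at most
$$1+\pi\left(e^{\gamma_{j-1}\theta m_{a'}}-1\right)\le1+\pi\,\gamma_{j-1}(1+2\theta)\,\theta m_{a'}\le e^{\gamma_j\theta\pi m_{a'}}.$$
Since $m_a=\mu_a+\sum_{a'}(y_{a'}/y_a)m_{a'}$, multiplying the factors proves the claim. It follows that $\mathbb Ee^{\theta Z}\le e^{2\theta N}$, and Markov's inequality finishes the proof. ∎

### 2.4 The Algorithm

Fix a feasible tree $T^*$ for the analysis.

**Preprocessing.** If $W=0$, delete the edges of positive cost and set $W=1$. Treat $D=0$ in the same way. Replace each cost $c(e)$ by $\lfloor c(e)n/W\rfloor+1$. The costs are now positive integers and $c(T^*)<2n$. The original cost of any subgraph is at most $W/n$ times its new cost.

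Let $\beta=\lceil\log n\rceil$, and let $J$ be the least integer with $\beta^J\ge4n$. Then $J=O(\log n/\log\log n)$. For $0\le j\le J$, define
$$\ell_j(e)=\frac{c(e)}{2\beta^j}+\frac{d(e)}{4D},$$
where the second term is zero if $D=\infty$. Note that $\ell_{j+1}\le\ell_j$.

**The Tree of Hubs.** We use one family of hubs for each scale $j$.

- For $0<j<J$, the family $\mathcal H_j$ and its backbone are given by Theorem 2.3 with lengths $\ell_j$.
- The family $\mathcal H_0$ consists of the hubs $(\{v\},\{v\})$ for $v\in V$.
- The family $\mathcal H_J$ consists of the single hub $(V,\{r\})$.

The last two families need no backbone.

A level-$j$ node of $\mathcal T$ is a sequence of hubs, one from each of $\mathcal H_J,\mathcal H_{J-1},\dots,\mathcal H_j$, whose clusters have a vertex in common. Its parent is obtained by dropping the last hub. Once the common vertex is fixed, there are at most $\lambda$ choices for each hub. Therefore
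$$|\mathcal T|\le(J+1)\,n\,\lambda^J=n^{O(1)},$$
and $\mathcal T$ can be listed in polynomial time.

For a node $a$, let $K_a$ be the core of its last hub, and fix a vertex $o_a\in K_a$. In particular, $o_{\rm root}=r$.

**The Linear Program.** There is a variable $y_a$ for every node, a flow $f_a$ in $G$ for every non-root node, and a variable $z^g_u\ge0$ for every group $S_g$ and level-$0$ node $u$ with $o_u\in S_g$.

A flow is a nonnegative combination of paths, where a single vertex counts as a path. We write $f_a(v)$ for the amount on the paths that contain $v$, and set $f_{\rm root}=0$. Flows are encoded by edge variables in the usual way. Any cycles in a solution can be discarded without violating a constraint.

- **(L1)** $y_{\rm root}=1$, and $0\le y_a\le y_{p(a)}$ for all other nodes.
- **(L2)** For each node $a$ of level $j<J$, the flow $f_a$ goes from $K_a$ to $K_{p(a)}$, has value $y_a$, and has total $\ell_{j+1}$-length at most $y_a$.
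- **(L3)** $\sum_{a\ne\rm root}\beta^{\,\mathrm{level}(a)}y_a\le8nJ$.
- **(L4)** $\sum_{a'\in\mathcal T_a}f_{a'}(v)\le2\beta J\,b(v)\,y_a$ for all nodes $a$ and vertices $v$.
- **(L5)** For each $g$, the weights $z^g$ have total $1$, and $z^g(\mathcal T_a)\le y_a$ for all $a$.

**Lemma 2.7.** *With probability at least $7/8$ over the choice of the hubs, the program is feasible.*

*Proof.* Follow an Euler tour of $T^*$ from $r$, and stamp each visit to a vertex with the cost traveled so far. The stamps are distinct integers in $[0,4n)$. A vertex $v$ is visited at most $b(v)+1\le2b(v)$ times.

Each interval $[i\beta^j,(i+1)\beta^j)$ that contains a stamp defines a *level-$j$ piece*. This is the subtree of $T^*$ traversed between the first and last visits in the interval. The nesting of the intervals arranges the pieces in a tree. The pieces have the following properties.

- The level-$J$ piece is $T^*$, and the level-$0$ pieces are single vertices.
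- Each piece is contained in its parent and has at most $\beta$ children.
- For $j<J$, there are at most $\lceil 4n/\beta^j\rceil\le8n/\beta^j$ level-$j$ pieces.
- A vertex $v$ lies in at most $2b(v)$ pieces of each level.
- A level-$j$ piece has $\ell_j$-diameter at most $1$, because every path in it has cost less than $\beta^j$ and $d$-length at most $2D$.

There are at most $16n$ pieces below level $J$. By Theorem 2.3 and a union bound, with probability at least $7/8$ every level-$j$ piece is caught by a hub of $\mathcal H_j$, for all $j$. For $j=0$ and $j=J$ this is automatic. Fix one such hub for each piece.

For a piece $P$, let $a(P)$ be the sequence of hubs fixed for its ancestors, from the top down and ending with the hub of $P$ itself. All of their clusters contain $P$, so $a(P)$ is a node of $\mathcal T$. Set $y_a=1$ on the nodes of this form and $y_a=0$ elsewhere. Then (L1) and (L3) hold. Every group contains a visited vertex, and so gives a level-$0$ node that satisfies (L5).

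For each non-root node $a$ with $y_a=1$, choose one piece $P$ with $a(P)=a$. Let $P'$ be the parent of $P$. Then $P'$ meets $K_{p(a)}$, and it also meets $K_a$ because it contains $P$. Let $f_a$ be a unit flow on a path in $P'$ between these two cores. This satisfies (L2). All other flows are zero.

Distinct nodes choose distinct pieces, so each piece hosts at most $\beta$ paths. Hence at most $2\beta Jb(v)$ paths contain $v$, which gives (L4) when $y_a=1$. When $y_a=0$, both sides of (L4) vanish. ∎

**The Rounding.** Solve the program, and decompose each $f_a$ into paths. For a node $a$ of level $j<J$, at least half of $f_a$ lies on paths of $\ell_{j+1}$-length at most $2$. A *link* for $a$ is one of these paths, drawn with probability proportional to its flow. It contains a given vertex $v$ with probability at most $2f_a(v)/y_a$.

Run $N=\lceil(J+1)\ln(8q)\rceil$ independent trials on $\mathcal T$. Whenever a non-root node $a$ of level $j$ is selected, draw a link for it and buy a walk from $o_a$ to $o_{p(a)}$ made of three parts:

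1. an $\ell_j$-shortest path in the scale-$j$ backbone, from $o_a$ to the start of the link;
2. the link;
3. an $\ell_{j+1}$-shortest path in the scale-$(j+1)$ backbone, from the end of the link to $o_{p(a)}$.

The ends of the first part both lie in $K_a$, and the ends of the third part both lie in $K_{p(a)}$. By Theorem 2.3(2), the walk has $\ell_{j+1}$-length at most $2\alpha+2$. Its cost is therefore $O(\alpha\beta^{j+1})$, and its $d$-length is $O(\alpha D)$.

The union of the bought walks is connected and contains $r$. Return a $d$-shortest-path tree of this union, rooted at $r$.

*Proof of Theorem 2.1.* Assume that the program is feasible.

*Groups.* By (L5) and Lemma 2.6(1), all trials miss a given group with probability at most $e^{-N/(J+1)}\le1/(8q)$. So the tree is valid with probability at least $7/8$.

*Cost.* By (L3), one trial has expected cost $O(\alpha\beta Jn)$. With probability at least $7/8$, the total cost is
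$$O(N\alpha\beta Jn)=O(n\log^6n\log2q).$$
Multiplying by $W/n$ gives the bound for the original costs.

*Radius.* For every selected node $a$, the vertex $o_a$ is joined to $r$ by at most $J$ bought walks. So every vertex of the union is within $d$-distance $O(J\alpha D)=O(D\log^4n)$ of $r$.

*Degrees.* The backbones together add $O(J\log^3n)=O(\log^4n)$ to any degree. To bound the contribution of the links, fix $v$. Let $X_a=1/(4\beta Jb(v))$ if the link of $a$ contains $v$, and let $X_a=0$ otherwise. Then
$$y_a\mu_a\le\frac{f_a(v)}{2\beta Jb(v)},$$
so (L4) implies the hypothesis of Lemma 2.6(2). Apply it with $s=\ln(8n)$. With probability at least $1-1/(8n)$, the number of links that contain $v$ is at most
$$4\beta Jb(v)\bigl(2N+4(J+1)\ln(8n)\bigr)=O(\log^3n\log nq)\,b(v).$$
Each link adds at most $2$ to the degree of $v$. By a union bound, all degree bounds hold with probability at least $7/8$.

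Together with Lemma 2.7, the algorithm succeeds with probability at least $1/2$. Success can be checked, so $O(\log n)$ repetitions succeed with high probability. ∎

## 3 Telephone $k$-Multicast

Here a root $r$ holds a message, and we must inform at least $k$ vertices of a terminal set $R$ in as few rounds as possible.

**Theorem 3.1.** *Telephone $k$-multicast in undirected graphs has a randomized polynomial-time $O(\log^7n)$-approximation.*

We first replace the groups by a quota. The reduction by random grouping follows Kortsarz and Nutov [KN22].

**Lemma 3.2.** *Suppose that some tree $T^*$ contains $r$ and at least $k$ terminals, and obeys the bounds $W$, $b$, and $D$. In randomized polynomial time we can find, with high probability, a tree that contains $r$ and at least $k$ terminals, with cost $O(\log^9n)W$, degrees $O(\log^6n)b(v)$, and radius $O(\log^4n)D$.*

*Proof.* We collect terminals in phases. Suppose that $k'\geq 1$ more are needed. Then $T^*$ contains at least $k'$ uncollected terminals.

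Put $q=\max\{1,\lfloor k'/(10\ln n)\rfloor\}$, and assign each uncollected terminal independently to one of $q$ groups, uniformly at random. If $q=1$, then $T^*$ meets the only group. Otherwise it misses a given group with probability at most $e^{-k'/q}\le n^{-10}$. Thus, with high probability, Theorem 2.1 collects at least $q\ge k'/(20\ln n)$ new terminals.

After $O(\log^2n)$ phases we have $k$ terminals. Return a $d$-shortest-path tree, rooted at $r$, of the union of the trees found. Costs and degrees add over the phases, while the radius is at most the largest radius of a phase. ∎

The conversion from trees to schedules is standard; compare [Rav94].

**Lemma 3.3.** *In a rooted tree of depth $L$ and maximum degree $\Delta$, the root can inform all vertices in $L+\Delta\log n$ rounds. In the same number of rounds, it can gather the messages of all vertices.*

*Proof.* Once informed, each vertex calls its children in order of decreasing subtree size. On a path from the root, a step to a first child takes one round. Any other step takes at most $\Delta$ rounds and at least halves the subtree size, so there are at most $\log n$ such steps. To gather, run this schedule backwards. ∎

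*Proof of Theorem 3.1.* Try every value $D\le n$ for the optimal number of rounds, and keep the shortest schedule found.

In an optimal schedule, the edges along which vertices are first informed form a tree. Its depth and its maximum degree are both at most $D$. Apply Lemma 3.2 with zero costs, unit lengths, and $b\equiv D$. This gives a tree of depth $O(D\log^4n)$ and degree $O(D\log^6n)$. By Lemma 3.3, it can be informed in $O(D\log^7n)$ rounds. ∎

## 4 Multicommodity Multicast

Now there are $q\le n^2$ pairs $(s_i,t_i)$, and each $t_i$ must learn the message of $s_i$. As in [NR14], one call can carry any number of messages.

**Theorem 4.1.** *Multicommodity multicast in undirected graphs has a randomized polynomial-time $O(\log^{10}n)$-approximation.*

The edges used by a $D$-round schedule form a subgraph of maximum degree at most $D$, in which every pair is within $D$ hops. Our main task is to approximate such a subgraph.

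We will connect both ends of each pair to a common hub. We do not know which hub is the right one. Each end has only $\lambda$ candidates, though, and we use groups to force progress through these candidates.

**Lemma 4.2.** *Suppose that a subgraph $H^*$ of maximum degree at most $D$ contains, for every $i$, an $s_i$–$t_i$ path $P_i$ with at most $D$ edges. In randomized polynomial time we can find, with high probability, a subgraph of maximum degree $O(D\log^8n)$ in which every pair is within $O(D\log^4n)$ hops.*

*Proof.* Apply Theorem 2.3 with all edge lengths equal to $1/D$. With high probability, every $P_i$ is caught by some hub $(C_i,K_i)$.

Form a graph $G^+$ from disjoint copies of $G[C]$, one for each hub $(C,K)$. Add a root $r$ adjacent to the vertices of $K$ in each copy. This graph has at most $\lambda n+1$ vertices. Give its edges zero cost and unit length. Let every vertex other than $r$ have degree bound $D+1$, leave $r$ unconstrained, and set the radius budget to $D+1$.

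Consider the subgraph of $G^+$ formed by the edges at $r$ and the copies of the graphs $H^*[C]$. Let $T^*$ be its breadth-first tree from $r$, truncated at depth $D+1$. This tree obeys all the bounds. For every $i$, it contains the copies of both $s_i$ and $t_i$ that belong to the hub $(C_i,K_i)$, because $P_i$ lies in $H^*[C_i]$ and meets $K_i$.

We work in phases. A vertex of $G^+$ is *reached* if it lies in the tree of an earlier phase. A pair is *done* if, for some hub, the copies of both $s_i$ and $t_i$ in that hub are reached. For each pair that is not done, create one group, consisting of all unreached copies of $s_i$ and all unreached copies of $t_i$.

The tree $T^*$ meets each of these groups. Indeed, if pair $i$ is not done, at least one of its two copies in $(C_i,K_i)$ is unreached. So Theorem 2.1 applies. It returns a tree of radius $O(D\log^4n)$ whose non-root degrees are $O(D\log^4n)$.

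In each phase, every pair that is not done gains a reached copy. A pair has at most $2\lambda$ copies, and it is done at the latest when all of them are reached. Hence $2\lambda$ phases suffice.

Remove $r$ from all the trees, map the remaining edges back to $G$, and add the backbone. Every vertex has at most $\lambda$ copies, so its degree is
$$2\lambda\cdot\lambda\cdot O(D\log^4n)+O(\log^3n)=O(D\log^8n).$$
Both ends of each pair are within $O(D\log^4n)$ hops of a common core. Any two vertices of that core are within $\alpha D$ hops of each other in the backbone. ∎

*Proof of Theorem 4.1.* Gathering and then broadcasting in each connected component takes at most $2n$ rounds. So we can try every value $D\le2n$ for the optimum, and keep the shortest correct schedule.

For the right value, Lemma 4.2 gives a subgraph $G'$ of maximum degree $\Delta=O(D\log^8n)$ in which every pair is within $L=O(D\log^4n)$ hops. Apply Lemma 2.5 to $G'$ with $x=0$ and all edge lengths equal to $1/(4\eta L)$. Then $B=\emptyset$, and every cluster has a spanning tree of depth at most $2\eta L$. Each pair lies in a single cluster with probability at least $1/2$.

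In all clusters in parallel, gather every message at the center and then broadcast them all. By Lemma 3.3, this takes $O((L+\Delta)\log n)$ rounds. After $O(\log n)$ independent repetitions, all pairs are served with high probability. The total number of rounds is $O((L+\Delta)\log^2n)=O(D\log^{10}n)$. ∎

## 5 Conclusion and Open Problems

We have shown that in undirected graphs, degree bounds can be added to the group Steiner problem at a polylogarithmic price and in polynomial time. Two multicast problems have polylogarithmic approximations as a consequence. Our ratios are still well above those known without degree bounds, and above those achievable in quasi-polynomial time.

**Open Question 5.1.** Is there a polynomial-time algorithm that loses only $O(\log^2n\log q)$ in cost and a polylogarithmic factor in degree?

Three of the logarithms in our cost ratio come from the diameter of the cores.

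**Open Question 5.2.** What is the best trade-off in Theorem 2.3 among the overlap $\lambda$, the diameter $\alpha$, and the degree of the backbone?

Finally, the hierarchy starts from all $n$ vertices, even when there are few demands.

**Open Question 5.3.** Does multicommodity multicast have an approximation ratio that is polylogarithmic in the number of pairs alone?
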